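# Critical window and Binder ratio of the weakly self-avoiding walk on the four-dimensional torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove logarithmic finite-size scaling for the continuous-time weakly self-avoiding walk on four-dimensional tori, at small coupling and for side lengths $L$ that are powers of a large integer. Throughout a critical window of width $L^{-2}(\ln L)^{-1/4}$, the susceptibility is $L^2(\ln L)^{1/2}$ times the complete-graph profile. We also determine the first correction to this profile, whose amplitude does not depend on the coupling. At the critical point, the walk length is asymptotically half-normal on the scale $L^2(\ln L)^{1/4}$, the specific heat grows as $(\ln L)^{1/2}$, and the nonzero Fourier modes of the susceptibility carry no logarithm. The Binder ratio of the length is
$$Q_N=\frac{\pi}{2}-\frac{2(\pi-3)\ln 2}{\sqrt{\pi\ln L}}+O\big((\ln L)^{-3/4+o(1)}\big).$$
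For this model, this answers a question left open by the simulations of Fang, Deng and Zhou.

## I. Introduction

The self-avoiding walk (SAW) is the $n=0$ member of the O($n$) family and has upper critical dimension four. For the continuous-time weakly self-avoiding walk on $\mathbb Z^4$, Bauerschmidt, Brydges and Slade [1] proved by a renormalization group (RG) method that the susceptibility obeys
$$\chi(\nu_c+\varepsilon)\sim A\,\varepsilon^{-1}(\ln\varepsilon^{-1})^{1/4},\qquad \varepsilon\downarrow0. \tag{1}$$
There the volume tends to infinity before the critical point is approached. Finite-size scaling (FSS) concerns the regime in which the two limits are taken together.

Above four dimensions, FSS with periodic boundary conditions is governed by the constant mode of the field [2] and resembles that of the complete graph. On the complete graph the critical SAW has a half-normal length $\mathcal N$ [3], so the Binder ratio $Q_N=\langle\mathcal N^2\rangle/\langle\mathcal N\rangle^2$ tends to $\pi/2$.

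In four dimensions, field theory predicts additional logarithms [2,4]. Fang, Deng and Zhou [5] tested the scaling form of Ref. [6] by simulating the SAW up to $L=768$. Their data support the laws
$$\chi\sim L^2(\ln L)^{2\hat y_h},\qquad N\sim L^2(\ln L)^{\hat y_t},\qquad C\sim(\ln L)^{2\hat y_t}$$
for the susceptibility, mean length and specific heat, with $\hat y_h=0.251(2)$ and $\hat y_t=0.25(3)$. The Binder ratio was less clear. A power-law extrapolation gave $1.528(3)$, while logarithmic extrapolations were compatible with $\pi/2$. The authors considered a deviation from $\pi/2$ likely and left the question open.

Rigorous FSS results for walks on tori concern $d>4$; see the review in Ref. [7], where the complete-graph profile is conjectured to hold also at $d=4$. The four-dimensional theorems known to us concern $|\varphi|^4$ models with $n\ge1$. Michta, Park and Slade [8] found the window profile on the hierarchical lattice. Park [9] treated the Euclidean torus at the critical point, to leading order, and stated the window profile as a conjecture.

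In this paper we establish the profile for the weakly self-avoiding walk on the Euclidean torus, together with its first correction. We use the RG estimates of Refs. [1,10] and, as in Refs. [8,9], integrate the constant mode last. Two obstacles remain.

First, the RG remainder is only known to be bounded at large constant fields. The last integral is therefore controlled only on the high-temperature side of the window, and not at $\nu_c$. We cross the window with a Tauberian argument that uses submultiplicativity of the walk partition function. Each use of submultiplicativity loses a factor $(\ln L)^{1/4}$, so our errors must be smaller than its inverse.

Second, the renormalized parameters of Ref. [1] come with no rate of convergence. We obtain a rate by evaluating one fixed observable, on a smaller torus, along different RG trajectories.

Section II defines the observables, states the theorem and lists the results we quote. Section III contains the proof, and Sec. IV is a discussion. Two estimates are proved in the Appendices.

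## II. Observables and FSS analysis

### A. Model and observables

Let $\Lambda$ be the four-dimensional torus of side $L$, and put $V=L^4$ and $\lambda=\ln L$. Let $\mathbf x(T)$ be the walk from the origin that jumps along each edge at rate one. Its self-intersection time is $J(T)=\int_0^T\!\int_0^T\mathbb 1\{\mathbf x(T_1)=\mathbf x(T_2)\}\,dT_1dT_2$. For $g>0$ define
$$c_L(T;k)=E\big[e^{-gJ(T)}e^{ik\cdot\mathbf x(T)}\big],\qquad \chi_{L,k}(\nu)=\int_0^\infty c_L(T;k)\,e^{-\nu T}dT .$$
We omit $k$ when $k=0$. Since $J(T)\ge T^2/V$, the function $\chi_{L,k}$ is entire. Dropping the interaction between two pieces of the walk gives
$$c_L(T+T')\le c_L(T)\,c_L(T'). \tag{2}$$
The susceptibility $\chi$ on $\mathbb Z^4$ is defined in the same way, and is finite exactly when $\nu>\nu_c$.

The length $\mathcal N$ has probability density $c_L(T)e^{-\nu T}/\chi_L(\nu)$. As in Ref. [5], we set
$$N=\langle\mathcal N\rangle,\qquad C=\mathrm{Var}(\mathcal N)/V,\qquad Q_N=\langle\mathcal N^2\rangle/N^2 .$$

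### B. Finite-size scaling forms

Let
$$M_l(s)=\int_0^\infty t^l e^{-t^2/2-st}\,dt,\qquad b=\frac{2\sqrt2\,\ln2}{\pi}.$$
The function $M_0$ is the complete-graph profile.

**Theorem.** *Let $B$ be a sufficiently large integer, and let $g>0$ be sufficiently small, depending on $B$. There is a constant $R>0$ with the following property. With $A$ as in Eq. (1), put*
$$X_L=\frac{R\,L^2\lambda^{1/2}}{\sqrt2\,\pi},\qquad T_L=\frac{X_L}{A\,(2\lambda)^{1/4}} .$$
*As $L\to\infty$ through powers of $B$, uniformly for $s$ in compact subsets of $\mathbb C$,*
$$\chi_L(\nu_c+s/T_L)=X_L\Big[M_0(s)+b\lambda^{-1/2}M_1(s)+O(\lambda^{-3/4+o(1)})\Big]. \tag{3}$$
*If $kL/2\pi$ is a fixed nonzero integer vector, then*
$$\chi_{L,k}(\nu_c+s/T_L)=R\,|k|^{-2}+O(X_L\lambda^{-3/4+o(1)}). \tag{4}$$

The relative error in Eq. (4) is $O(\lambda^{-1/4+o(1)})$. Since $X_L\propto L^2\lambda^{1/2}$ and $T_L\propto L^2\lambda^{1/4}$, the theorem gives $\hat y_h=\hat y_t=1/4$.

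### C. Renormalization group input

We now state the published results that we use. Constants in $O(\cdot)$ and $\lesssim$ may depend on $B$ and $g$, but not on $L$, $\nu$ or the fields.

*Field representation* [1, Secs. 3–5]. Let $\phi$ be a complex boson field and $\psi,\bar\psi$ fermion fields. Put $\tau_x=\phi_x\bar\phi_x+\psi_x\bar\psi_x$, and let $\tau_{\Delta,x}$ be the analogous symmetrized form built from $-\Delta$. Write $U(Y)=\sum_{x\in Y}U_x$ and $\hat\phi_k=V^{-1/2}\sum_xe^{ik\cdot x}\phi_x$. Then
$$\chi_{L,k}(\nu)=\int e^{-(\tau_\Delta+g\tau^2+\nu\tau)(\Lambda)}\,|\hat\phi_k|^2. \tag{5}$$

Let $\mathbb E_\Gamma$ be the Gaussian super-expectation with covariance $\Gamma$, and let $\Gamma*F$ be the corresponding convolution of a form $F$. Covariances add under convolution, and convolution preserves supersymmetry. We write $F^0$ for the fermion-free part of $F$.

Given $m^2>0$ and $z_0>-1$, rescaling the fields gives
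$$\chi_{L,k}=(1+z_0)\,\mathbb E_G\big[|\hat\phi_k|^2Z_0\big],\qquad G=(-\Delta+m^2)^{-1},\qquad Z_0=e^{-U_0(\Lambda)} .$$
Here $U_i=g_i\tau^2+\nu_i\tau+z_i\tau_\Delta$, with $g_0=g(1+z_0)^2$ and $\nu_0=(1+z_0)\nu-m^2$. By supersymmetry, $\mathbb E_\Gamma Z_0=1$.

On $\mathbb Z^4$, the Green function decomposes as $G_{\mathbb Z^4}=\sum_{i\ge1}\Gamma_i$ [10, III, Prop. 6.1]. Each $\Gamma_i$ is positive semidefinite and has range less than $B^i/2$. For each fixed $\alpha$, uniformly in small $m^2$,
$$|\nabla^\alpha\Gamma_i|\lesssim B^{-i(2+|\alpha|)}. \tag{6}$$
Put $w_i=\Gamma_1+\dots+\Gamma_i$. We always write $L=B^{j+1}$, and we stop the RG at scale $j$, where $\Lambda$ consists of $B^4$ blocks.

*Norms* [10, I and IV]. For a fixed integer $p$, let
$$\|f\|_{\mathfrak h}=\mathfrak h^{-1}\sup_{x,\,|\alpha|\le p}B^{j|\alpha|}|\nabla^\alpha f_x| ,$$
and similarly for functions of several points. The $T_\phi$ seminorm $\|F\|_{\phi,\mathfrak h}$ is the dual norm of the Taylor coefficients of $F$ at $\phi$, with at least ten boson derivatives included. It is submultiplicative and increasing in $\mathfrak h$. It bounds, up to a constant, the derivatives of $F$ along directions of unit norm. For a polynomial of degree $l\le10$,
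$$\|F\|_{\phi,\mathfrak h}\le(1+\|\phi\|_{\mathfrak h})^l\|F\|_{0,\mathfrak h}.$$

Two values of $\mathfrak h$ occur: $\ell=\ell_0B^{-j}$ and $h\asymp g_j^{-1/4}B^{-j}$. The constant $\ell_0$ only has to be large, depending on $B$, and we fix it in Appendix A before choosing $g$. If $\|\Gamma\|_{\ell/2}\le1$ and $\mathfrak h\ge\ell$, then
$$\|\Gamma*F\|_{\phi,\mathfrak h/2}\le E\,\|F\|_{\phi+\xi,\mathfrak h}, \tag{7}$$
where $\xi$ is the Gaussian boson field with covariance $\Gamma$.

*The critical trajectory.* For each small $\varepsilon=\nu-\nu_c>0$, one can choose $m^2>0$ and $z_0=O(g)$ so that the following statements hold.

**(R1)** [1, Thm. 4.1 and Prop. 4.2.] We have $\chi(\nu)=(1+z_0)/m^2$. In particular, $m^2\le\varepsilon$ for small $\varepsilon$, by Eq. (1).

**(R2)** [1, Secs. 6–8.] The couplings $U_i$ do not depend on $L$. They satisfy $0<g_{i'}\lesssim g_i$ for $i'\ge i$, and $B^{2i}|\nu_i|+|z_i|\lesssim g_i$. Let $i_m=\lfloor\log_Bm^{-1}\rfloor$ and $\vartheta_i=2^{-(i-i_m)_+}$. There are variables $\check g_i=g_i+O(g_i^2)$ such that
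$$\check g_{i+1}=\check g_i-8\check g_i^2\sum_x\big[w_{i+1}(x)^2-w_i(x)^2\big]+O(\vartheta_ig_i^3),$$
$$\nu_{i+1}=\nu_i+2g_i\Gamma_{i+1}(0)+O(B^{-2i}g_i^2).$$
The sum over $x$ is $O(\vartheta_i)$. The constants in (R2) do not depend on $g$.

**(R3)** [1, Secs. 6–8; 10, IV, Sec. 1.1 and Prop. 4.1; V, Sec. 1.7.] We have
$$Z_j:=w_j*Z_0=I(\Lambda)+\sum_{P\ne\emptyset}I(\Lambda\setminus P)K(P).$$
Here $P$ runs over unions of blocks. The factor $I$ is the product, over blocks $Y$, of $I(Y)=e^{-U_j(Y)}[1+W(Y)]$.

The polynomial $W(Y)$ has degree six and satisfies $\|W(Y)\|_{0,\ell}\lesssim g_j^2$. Its sixth-degree part is half the single $w_j$-contraction of $g_j\tau^2(Y)$ with $g_j\tau^2(\Lambda)$.

For every field $\xi$ and every constant field $\phi_0$,
$$\|K(P)\|_{\xi,\ell}\lesssim g_j^3\,e^{B^4\|\xi\|_\ell^2},\qquad \|K(P)\|_{\phi_0+\xi,h}\lesssim g_j^{3/4}e^{B^4\|\xi\|_\ell^2}. \tag{8}$$
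These are the two components of the bound $\|K_j\|_{\mathcal W_j}\lesssim g_j^3$. The second is uniform in $\phi_0$ because the large-field regulator is unchanged when a constant is added to the field.

**(R4)** [1, Lemma 8.6 and the proof of Thm. 4.1.] Let a prime denote $\partial/\partial\nu_0$ at fixed $m^2,g_0,z_0$. There is a number $\kappa(\varepsilon)\asymp1$ such that
$$\nu_i'=\kappa\,g_i^{1/4}[1+O(\vartheta_ig_i)],\qquad \frac{d}{d\nu}\frac1{\chi}=\lim_{i\to\infty}\nu_i' .$$
Moreover,
$$|g_j'|+|z_j'|+\|W'(Y)\|_{0,\ell}\lesssim g_jL^2\nu_j',\qquad \|K'(P)\|_{\xi,\ell}\lesssim g_j^2L^2\nu_j'\,e^{B^4\|\xi\|_\ell^2}.$$

The finite-volume statements of Ref. [1] assume $m^2\gtrsim L^{-2}$. That assumption enters only in the final RG step, from scale $j$ to $j+1$, which we do not use. The single-step estimates at all earlier scales hold for every small $m^2\ge0$ [10, V, Sec. 1.3]. The inductions over scales that give (R3) and (R4) therefore hold for these masses as well.

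## III. Results

### A. Integration of the nonzero modes

We first solve the recursions in (R2). Let $\lambda_i=\ln\min(B^i,m^{-1})$. By Eq. (6), $w_i$ differs from $G_{\mathbb Z^4}$ by $O(B^{-2i})$, and it vanishes for $|x|\ge B^i/2$. The Green function is $(4\pi^2|x|^2)^{-1}[1+O(m|x|+|x|^{-1})]$ for $|x|\le1/m$ and decays exponentially beyond. Hence $8\sum_xw_i(x)^2=\lambda_i/\pi^2+O(1)$.

Summing the recursion for $1/\check g_i$ gives
$$1/g_i=1/g_0+\lambda_i/\pi^2+O\Big(1+\sum_{l<i}\vartheta_lg_l\Big).$$
Inserting $g_l=O(g)$ shows that $g_i\lesssim1/(1+\lambda_i)$. Inserting this bound in turn gives, for large $\lambda_i$,
$$1/g_i=\lambda_i/\pi^2+O(\ln\lambda_i). \tag{9}$$

From now on $m^2\le L^{-2}$ and $\gamma:=g_j$, so that $\gamma=(\pi^2/\lambda)[1+O(\ln\lambda/\lambda)]$. We sum the recursion for $\nu_i$ from $j$ to infinity, using $\nu_i\to0$ and $g_i=\gamma+O((i-j)\gamma^2)$. This gives
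$$\nu_j=-2\gamma\,[G_{\mathbb Z^4}(0)-w_j(0)]+O(\gamma^2L^{-2}). \tag{10}$$

By Eq. (6), $\hat w_j(0)=\sum_xw_j(x)\le\theta L^2$ for some constant $\theta\ge1$. Let $\Pi$ be the projection onto constant fields. For $\hat w_j(0)\le a\le8\theta L^2$, put
$$G_a=G(1-\Pi)+a\Pi,\qquad \Gamma=G_a-w_j,\qquad \tilde Z=G_a*Z_0=\Gamma*Z_j .$$
The following lemma is proved in Appendix A.

**Lemma 1.** *The following estimates hold for large $L$.*

*(a) $\|\tilde Z-1\|_{0,\ell/2}\lesssim\gamma$, and $\|\tilde Z'+\nu_j'\tau(\Lambda)\|_{0,\ell/2}\lesssim\gamma L^2\nu_j'$.*

*(b) $\|\tilde Z\|_{\phi_0,h/2}\lesssim1$ for every constant field $\phi_0$.*

*(c) Let $a=\hat w_j(0)$. Write $f(T)=\tilde Z^0(\phi_0)$, where $\phi_0$ is constant and $T=V|\phi_0|^2$. Then, uniformly in $T\ge0$,*
$$f(T)=e^{-\gamma T^2/V-\nu_jT}\Big[1-2\gamma\Gamma(0)T+\frac{4a\gamma^2T^3}{V^2}\Big]+O(\gamma^{3/4}).$$

### B. Approach to the critical point

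**Lemma 2.** *There is a constant $R>0$ such that, as $\varepsilon\downarrow0$,*
$$1+z_0=R+O\Big(\frac1{\ln\varepsilon^{-1}}\Big),\qquad \chi(\nu_c+\varepsilon)=\frac{A(\ln\varepsilon^{-1})^{1/4}}{\varepsilon}\Big[1+O\Big(\frac{\ln\ln\varepsilon^{-1}}{\ln\varepsilon^{-1}}\Big)\Big].$$

*Proof.* Take an auxiliary torus of side $L$ and put $\mu=1/(4\theta L^2)$. Let $H_k(\nu)$ be the integral (5) with the extra factor $\exp\{-\mu[(\phi,\Pi\bar\phi)+(\psi,\Pi\bar\psi)]\}$. This function is defined without reference to $m^2$ or $z_0$, so it can be used to compare trajectories.

For $0<\nu-\nu_c\le\mu$, put $a=[m^2+(1+z_0)\mu]^{-1}$, which lies in $[\theta L^2,8\theta L^2]$. Rescaling and Gaussian integration by parts give
$$H_k=(1+z_0)\,\mathbb E_{G_a}\big[|\hat\phi_k|^2Z_0\big]=(1+z_0)\big[\hat G_a(k)+\hat G_a(k)^2\,\partial_k\bar\partial_k\tilde Z^0(0)\big], \tag{11}$$
where $\partial_k=\partial/\partial\hat\phi_k$.

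For $|k|\le2\pi/L$, the direction $V^{-1/2}e^{ik\cdot x}$ has $\|\cdot\|_\ell$-norm $O(1/L)$. Also $\partial_\nu=(1+z_0)\partial_{\nu_0}$ at fixed $m^2,z_0$. For $|k|=2\pi/L$, Lemma 1(a) therefore gives
$$H_k=(1+z_0)\hat G(k)\,[1+O(1/\lambda)],\qquad \partial_\nu H_0=-(1+z_0)^2a^2\nu_j'\,[1+O(1/\lambda)]. \tag{12}$$

We also need a crude bound. Each $\nu$-derivative inserts a factor $-(1+z_0)\tau(\Lambda)$ in the expectation in Eq. (11). Thus $\partial_\nu H_k$ and $\partial_\nu^2H_0$ are sums of polynomially many correlations of at most six fields.

By integration by parts, each such correlation is a combination of entries of $G_a$ and of derivatives of $\tilde Z$ at zero of order at most six. A point mass has norm $O(L^{p+1})$, so Lemma 1(a) bounds these derivatives by a power of $L$. Hence, for some fixed $p_0\ge1$,
$$|\partial_\nu H_k|+|\partial_\nu^2H_0|\le L^{p_0}\qquad(0<\nu-\nu_c\le\mu).$$

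Given $\varepsilon$, choose $L$ to be the largest power of $B$ with $\varepsilon L^{p_0+2}\le1$. Then $\lambda\asymp\ln\varepsilon^{-1}$. On the interval $(\nu_c,\nu_c+\varepsilon]$, the functions $H_k$ and $\partial_\nu H_0$ vary by at most $L^{-2}$, and $m^2L^2\le1/L$.

By Eq. (12), both $1+z_0$ and $\nu_j'$ are constant on this interval up to a relative error $O(1/\lambda)$. By (R4) and Eq. (9), $\kappa$ is constant there up to a relative error $O(\ln\lambda/\lambda)$. So $1+z_0$ and $\kappa$ converge to positive limits as $\varepsilon\downarrow0$, at these rates.

Finally, (R4) gives $d\chi^{-1}/d\nu=\kappa g_\infty^{1/4}$, while (R1) and Eq. (1) give $\ln m^{-2}=\ln\varepsilon^{-1}+O(\ln\ln\varepsilon^{-1})$. By Eq. (9), $d\chi^{-1}/d\nu$ is a constant times $(\ln\varepsilon^{-1})^{-1/4}$, with the stated relative error. Integrate from $\nu_c$, where $\chi^{-1}$ vanishes. Equation (1) identifies the constant. ∎

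### C. High-temperature side of the window

**Lemma 3.** *Equations (3) and (4) hold uniformly for real $s\in[1/\ln\lambda,\ \ln\lambda]$.*

*Proof.* Choose the trajectory with $\varepsilon=s/T_L$, and put $\omega=(2\gamma/V)^{1/2}$ and $\tilde s=m^2/\omega$. By (R1), Lemma 2 and Eq. (9),
$$\tilde s=s\,[1+O(\ln\lambda/\lambda)],\qquad (1+z_0)/\omega=X_L[1+O(\ln\lambda/\lambda)]. \tag{13}$$
In particular $m^2L^2=\lambda^{-1/2+o(1)}$. Take $a=\hat w_j(0)$ and $a'=m^{-2}-a>0$, so that $G=G_a+a'\Pi$.

*Step 1: an exact formula for the constant mode.* On constant fields, write $\tilde Z=F_0+F_1\hat\psi_0\bar{\hat\psi}_0$. Supersymmetry gives $\partial_0F_0=\bar{\hat\phi}_0F_1$ and $\bar\partial_0F_0=\hat\phi_0F_1$. Hence $F_0=f(T)$ and $F_1=df/dT$, with $T=|\hat\phi_0|^2$. The fermion bilinear has expectation $-a'$ under $\mathbb E_{a'\Pi}$, so
$$\mathbb E_{a'\Pi}\big[|\hat\phi_0|^2\tilde Z\big]=\int_0^\infty Te^{-T/a'}\Big(\frac f{a'}-\frac{df}{dT}\Big)dT=\int_0^\infty e^{-T/a'}f(T)\,dT .$$

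We evaluate the left side in a second way. The total constant boson mode is a sum of independent Gaussians with variances $a$ and $a'$. Given the total field, the second summand has mean $a'm^2$ times the total constant mode, and variance $aa'm^2$. Since $\mathbb E_GZ_0=1$, we obtain
$$\int_0^\infty e^{-T/a'}f(T)\,dT=(a'm^2)^2\frac{\chi_L}{1+z_0}+aa'm^2. \tag{14}$$

*Step 2: expansion.* Put
$$t=\omega T,\qquad \alpha=a\omega,\qquad \sigma=[\nu_j+2\gamma\Gamma(0)]/\omega .$$
Both $\alpha$ and $\sigma$ are $O(\gamma^{1/2})$, and $a'm^2=1-\alpha\tilde s$. Lemma 1(c) becomes
$$f=e^{-t^2/2}(1-\sigma t+\alpha t^3)+O(\gamma^{3/4}).$$
Insert this in Eq. (14) and expand to first order in $\alpha$ and $\sigma$. With $M_l=M_l(\tilde s)$,
$$\frac{\omega\chi_L}{1+z_0}=M_0-\sigma M_1+\alpha\big[-1+2\tilde sM_0-\tilde s^2M_1+M_3\big]+O\Big(\frac{\gamma^{3/4}}{\tilde s}+\gamma(1+\tilde s)^4\Big).$$
Integration by parts gives $M_1=1-\tilde sM_0$ and $M_{l+1}=lM_{l-1}-\tilde sM_l$ for $l\ge1$. The square bracket therefore equals $M_1$, and
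$$\frac{\omega\chi_L}{1+z_0}=M_0-(\sigma-\alpha)M_1+O(\lambda^{-3/4+o(1)}). \tag{15}$$

*Step 3: the shift.* We have $\alpha\omega=2\gamma a/V$ and
$$\Gamma(0)-a/V=V^{-1}\sum_{k\ne0}\hat G(k)-w_j(0).$$
By Eq. (10), the terms $w_j(0)$ cancel in $\sigma-\alpha$, leaving
$$\sigma-\alpha=\sqrt{2\gamma}\,\big[S_L+O(\gamma)\big],\qquad S_L=L^2\Big[\frac1V\sum_{k\ne0}\hat G(k)-G_{\mathbb Z^4}(0)\Big].$$
Appendix B shows that $S_L=-(\ln4)/\pi^2+O(\lambda^{-1/2+o(1)})$. Hence
$$\sigma-\alpha=-b\lambda^{-1/2}+O(\lambda^{-1+o(1)}).$$
Together with Eqs. (13) and (15), this proves Eq. (3) in the stated range.

*Step 4: nonzero modes.* As in Eq. (11),
$$\frac{\chi_{L,k}}{1+z_0}=\hat G(k)+\hat G(k)^2\,\mathbb E_{a'\Pi}\big[\partial_k\bar\partial_k\tilde Z\big].$$
Each direction involved has $\|\cdot\|_h$-norm $O(\omega^{1/2})$. By Lemma 1(b), on constant fields the form $\partial_k\bar\partial_k\tilde Z$ has fermion-free part $O(\omega)$, and its coefficient of $\hat\psi_0\bar{\hat\psi}_0$ is $O(\omega^2)$. Its expectation is therefore $O(\omega+a'\omega^2)=O(\omega(1+1/\tilde s))$. Thus
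$$\chi_{L,k}=R|k|^{-2}+O(L^2\lambda^{-1/2+o(1)}),$$
which implies Eq. (4). ∎

### D. Scaling behavior at and beyond $\nu_c$

The error $\gamma^{3/4}/\tilde s$ in the last proof diverges at the critical point. We now remove the restriction on $s$. The argument uses polynomial approximation in the manner of Karamata [11], with Eq. (2) controlling the tail.

*Proof of the theorem.* Define
$$\rho(t)=\frac{T_L}{X_L}\,c_L(tT_L)\,e^{-\nu_ctT_L},\qquad \rho_*(t)=e^{-t^2/2}\big(1+b\lambda^{-1/2}t\big).$$
Equation (3) is the assertion that $\int_0^\infty e^{-st}(\rho-\rho_*)\,dt=O(\eta)$, where $\eta$ denotes any quantity of the form $\lambda^{-3/4+o(1)}$. Put
$$t_*=(\ln\lambda)^{2/3},\qquad d=\Big\lfloor\frac{\ln\lambda}{\sqrt{\ln\ln\lambda}}\Big\rfloor,\qquad q(t)=1-e^{-t/t_*}.$$
For every constant $c$, both $e^{cd}$ and $e^{ct_*}$ are $\lambda^{o(1)}$.

*Step 1: polynomial test functions.* Expand $q^l$ binomially and apply Lemma 3 at $s=1/t_*,\dots,(l+1)/t_*$. This gives
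$$\Big|\int_0^\infty e^{-t/t_*}q^l\,(\rho-\rho_*)\,dt\Big|\le\eta\qquad(0\le l\le d). \tag{16}$$
Since $q\le t/t_*$, we have $\int q^d\rho_*\,dt\le(c\sqrt d/t_*)^d\le\lambda^{-1}$ for large $L$. Therefore
$$\int_0^\infty e^{-t/t_*}q^d\,(\rho+\rho_*)\,dt\le\eta. \tag{17}$$

*Step 2: the tail.* On $[t_*,2t_*]$, the weight $e^{-t/t_*}q^d$ is at least $\lambda^{-o(1)}$. By Eq. (17), some $t_0\in[t_*,2t_*]$ satisfies $\rho(t_0)\le\eta$. Since $X_L/T_L\asymp\lambda^{1/4}$, Eq. (2) gives, for all $t\ge0$,
$$\rho(t+t_0)\le\frac{X_L}{T_L}\,\rho(t_0)\rho(t)\le\lambda^{-1/2+o(1)}\rho(t).$$
Also $\int_0^{t_0}\rho\,dt\lesssim1$, by Eq. (16) with $l=0$. Fix $s_0>0$ and sum over the intervals $[lt_0,(l+1)t_0]$ with $l\ge2$. We obtain
$$\int_{4t_*}^\infty e^{s_0t}\rho\,dt\lesssim\sum_{l\ge2}\big(\lambda^{-1/2+o(1)}\big)^le^{s_0(l+1)t_0}\le\lambda^{-1+o(1)}. \tag{18}$$
The same bound holds for $\rho_*$, because $t_*^2\gg\ln\lambda$.

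*Step 3: approximation.* Let $s\in\mathbb C$ with $|s|\le s_0$. Then $e^{-st}=e^{-t/t_*}(1-q)^{st_*-1}$. Let $\mathcal P(q)$ be the Taylor polynomial of degree $d-1$ of $(1-q)^{st_*-1}$ at $q=0$.

Put $q_*=1-e^{-4}$. On the circle $|q|=(1+q_*)/2$, the function $(1-q)^{st_*-1}$ is bounded by $e^{ct_*}$. By Cauchy's estimates, the coefficients of $\mathcal P$ are at most $\lambda^{o(1)}$, and the Taylor remainder is at most $\lambda^{o(1)}q^d$ for $0\le q\le q_*$.

For $q_*\le q\le1$ we have $|\mathcal P(q)|\le\lambda^{o(1)}q^d$, since $q_*^{-d}=\lambda^{o(1)}$. So for all $t\ge0$,
$$\big|e^{-st}-e^{-t/t_*}\mathcal P(q)\big|\le\lambda^{o(1)}e^{-t/t_*}q^d+e^{s_0t}\,\mathbb 1\{t>4t_*\}. \tag{19}$$
By Eqs. (17) and (18), the right side has integral at most $\eta$ against $\rho+\rho_*$. By Eq. (16), $e^{-t/t_*}\mathcal P(q)$ has integral $O(\eta)$ against $\rho-\rho_*$. This proves Eq. (3).

*Step 4: nonzero modes.* Define $\rho_k$ as $\rho$, with $c_L(T;k)$ in place of $c_L(T)$. Then $|\rho_k|\le\rho$. By Lemma 3, Eq. (16) holds with $\rho_k$ in place of $\rho$, and with a point mass $R/(|k|^2X_L)$ at $t=0$ in place of $\rho_*$. The left side of Eq. (19) vanishes at $t=0$, so Step 3 gives Eq. (4). ∎

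### E. Binder cumulant $Q_N$

**Corollary.** *At $\nu=\nu_c$, the variable $\mathcal N/T_L$ converges to the absolute value of a standard normal variable, in distribution and with all exponential moments. With an error $O(\lambda^{-3/4+o(1)})$ in each line,*
$$
\begin{aligned}
\chi_L/X_L&=\sqrt{\pi/2}+b\lambda^{-1/2},\\
N/T_L&=\sqrt{2/\pi}+(1-2/\pi)\,b\lambda^{-1/2},\\
CV/T_L^2&=1-2/\pi+\sqrt{2/\pi}\,(4/\pi-1)\,b\lambda^{-1/2},\\
Q_N&=\frac\pi2-\frac{2(\pi-3)\ln2}{\sqrt{\pi\ln L}} .
\end{aligned}
$$
*Moreover, $\chi_L/\chi_{L,k}\sim2\pi^{3/2}\sqrt{\ln L}$ for $|k|=2\pi/L$.*

*Proof.* By Eq. (3), $\langle e^{-s\mathcal N/T_L}\rangle\to M_0(s)/M_0(0)$ for every $s$. This is the first assertion.

Equation (3) is uniform on complex discs, so it may be differentiated. With $\beta=b\lambda^{-1/2}$,
$$\int_0^\infty t^l\rho\,dt=M_l(0)+\beta M_{l+1}(0)+O(\eta).$$
The values of $M_0,\dots,M_3$ at zero are $\sqrt{\pi/2},\,1,\,\sqrt{\pi/2},\,2$, and the four expansions follow. In particular,
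$$Q_N=\frac{(\sqrt{\pi/2}+\beta)(\sqrt{\pi/2}+2\beta)}{(1+\beta\sqrt{\pi/2})^2}+O(\eta)=\frac\pi2-(\pi-3)\sqrt{\frac\pi2}\,\beta+O(\eta).$$
The last assertion follows from Eq. (4). ∎

## IV. Discussion

For the weakly self-avoiding walk, we have proved the laws for $\chi$, $N$, $C$ and $\chi_k$ observed in Ref. [5], and found their scaling functions. Of the two scenarios considered there for $Q_N$, the logarithmic approach to $\pi/2$ is the one that holds in this model.

The first correction is a shift of the window variable $s$ by $b/\sqrt{\ln L}$ toward the dense phase. Shifts of this type are familiar from the field theory of spin models [2,12]. Here the amplitude is exact and independent of $g$, so it gives a test for simulations that has no adjustable parameter.

The two terms in our formula for $Q_N$ equal about $1.51$ at $L=48$ and $1.53$ at $L=768$. This offers an explanation of the apparent limit $1.528(3)$ in Ref. [5]. The comparison is only indicative, since our error bound is not small at these sizes.

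The theorem requires small $g$ and side lengths that are powers of $B$. Its extension to the strictly self-avoiding walk rests on universality and is not proved here. We also do not treat the unwrapped end-to-end distance, the Fourier modes of the length, or the numerical value of the critical fugacity.

## Appendix A: Proof of Lemma 1

*The fluctuation field.* For $k\ne0$ we have $\hat\Gamma(k)=\sum_{i>j}\hat\Gamma_i(k)\ge0$. Equation (6), the finite range and summation by parts give $\hat\Gamma_i(k)\lesssim B^{2i}(B^i|k|)^{-l}$ for every fixed $l$. Also $0\le\hat\Gamma(0)\le8\theta L^2$. Hence
$$0\le\hat\Gamma(k)\lesssim L^2(1+|k|L)^{-l},$$
with constants independent of $\ell_0$. In particular, $\Gamma(0)\lesssim L^{-2}$ and $\|\Gamma\|_{\ell/2}\lesssim\ell_0^{-2}$.

Let $\xi$ have covariance $\Gamma$, and put $y=\|\xi\|_\ell$. Then
$$y\lesssim\ell^{-1}V^{-1/2}\sum_k(1+|k|L)^p|\hat\xi_k| .$$
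This is a combination of moduli of standard complex Gaussians whose coefficients sum to $O(1/\ell_0)$. We fix $\ell_0$ so large that Eq. (7) applies and, by Jensen's inequality,
$$E\,\Omega\le2,\qquad \Omega:=e^{8B^4y^2}.$$

*Stability and part (b).* Write $\phi=\phi_0+\xi$, with $\phi_0$ constant, and put $r=|\phi_0|/\ell$ and $u=\gamma^{1/4}r$. Submultiplicativity gives
$$\|e^{-F}\|\le\exp\big[-F^0(\phi)+\|F-F^0(\phi)\|\big],$$
where $F^0(\phi)$ is treated as a real number. From $\|\tau_x-|\phi_x|^2\|_{\phi,h}\le2h|\phi_x|+2h^2$ we get
$$\|\tau_x^2-|\phi_x|^4\|_{\phi,h}\le\tfrac12|\phi_x|^4+ch^4 .$$
By (R2), the quadratic part of $U_j(Y)$ has norm $O(\gamma^{1/2}(1+u+y)^2)$. Also $|\phi_x|\ge\ell(r-y)_+$. For $0\le x\le1$ and large $L$, it follows that
$$\|e^{-xU_j(Y)}\|_{\phi,h}\le e^{x[c-c'(u-\gamma^{1/4}y)_+^4+c\gamma^{1/2}(1+u+y)^2]}\lesssim e^{x(y^2-u^2)}. \tag{A1}$$

Since $W$ has degree six, $\|W(Y)\|_{\phi,h}\lesssim\gamma^{1/2}(1+u+y)^6$. Hence $\|I(Y)\|_{\phi,h}\lesssim e^{2y^2}$. The number of sets $P$ does not depend on $L$, so Eq. (8) gives
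$$\|Z_j\|_{\phi,h}\lesssim\Omega,\qquad \|Z_j-I(\Lambda)\|_{\phi,h}\lesssim\gamma^{3/4}\Omega. \tag{A2}$$
Part (b) follows from Eq. (7).

*Part (a).* Take $\phi_0=0$. Then $\|U_j(Y)\|_{\xi,\ell}\lesssim\gamma(1+y)^4$ and $\|W(Y)\|_{\xi,\ell}\lesssim\gamma^2(1+y)^6$. Equation (A1) gives $\|I(Y)-1\|_{\xi,\ell}\lesssim\gamma e^{2y^2}$. From $I'=-U_j'I+e^{-U_j}W'$ and (R4),
$$\|I'(Y)+\nu_j'\tau(Y)\|_{\xi,\ell}\lesssim\gamma L^2\nu_j'\,e^{3y^2}.$$
Combining these with the bounds on $K$ and $K'$, we find
$$\|Z_j-1\|_{\xi,\ell}\lesssim\gamma\Omega,\qquad \|Z_j'+\nu_j'\tau(\Lambda)\|_{\xi,\ell}\lesssim\gamma L^2\nu_j'\,\Omega .$$
Now apply Eq. (7) and the identity $\Gamma*\tau=\tau$.

*Part (c).* Here $\hat\Gamma(0)=0$, so $\sum_x\xi_x=0$. Let $|F|_\phi$ be the seminorm $\|F\|_{\phi,\ell}$ evaluated with the coefficients of $F$ frozen at $\phi$. It is submultiplicative and at most $\|F\|_{\phi,\ell}$. Applying Eq. (7) to the fermion integration alone gives
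$$|(\Gamma*F)^0(\phi_0)|\le E\,|F|_{\phi_0+\xi}. \tag{A3}$$

Put $v=\gamma T^2/V+\nu_jT$ and $D=U_j(\Lambda)-v$. With $\delta_x=\tau_x-|\phi_0|^2$,
$$D=(2\gamma|\phi_0|^2+\nu_j)\sum_x\delta_x+\gamma\sum_x\delta_x^2+z_j\tau_\Delta(\Lambda).$$
The terms of $\sum_x\delta_x$ that are linear in $\xi$ cancel, and $\tau_\Delta(\Lambda)$ does not depend on $\phi_0$. Therefore
$$|D|_\phi\lesssim\gamma(1+r)^2(1+y)^4\lesssim\gamma^{1/2}(1+u)^2(1+y)^4 .$$
Taylor's formula reads
$$e^{-U_j(\Lambda)}=e^{-v}(1-D)+\int_0^1(1-x)D^2e^{-(1-x)v}e^{-xU_j(\Lambda)}dx .$$
By Eq. (A1) and $e^{-v}\lesssim e^{-u^2}$, the integral has seminorm $O(\gamma(1+u)^4(1+y)^8e^{B^4y^2-u^2})$.

Next consider $W$. At the constant field $\phi_0$, the sixth-degree part of $\sum_YW(Y)$ is
$$\tfrac12\cdot2\cdot(2\gamma|\phi_0|^3)^2\,V\hat w_j(0)=4a\gamma^2T^3/V^2 .$$
Every other term of $W$ contains at most five factors of $\phi_0$, and so has seminorm $O(\gamma^2(1+r+y)^5(1+y))$. A product of two or more factors $W(Y)$ carries at least one power of $\gamma$. Hence
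$$\Big|\prod_Y[1+W(Y)]-1-\frac{4a\gamma^2T^3}{V^2}\Big|_\phi\lesssim\gamma^{3/4}(1+u+y)^{6B^4}.$$

We multiply the two expansions. The factor $e^{-u^2}$ absorbs all powers of $u$. With Eq. (A2), this gives
$$\Big|Z_j-e^{-v}\Big(1-D+\frac{4a\gamma^2T^3}{V^2}\Big)\Big|_\phi\lesssim\gamma^{3/4}\Omega .$$
Finally, $\Gamma*U_j=U_j+2\gamma\Gamma(0)\tau$, so $(\Gamma*D)^0(\phi_0)=2\gamma\Gamma(0)T$. Equation (A3) completes the proof. ∎

## Appendix B: The torus constant

Let $p_T$ and $p_T^\Lambda$ be the transition kernels of the free walk on $\mathbb Z^4$ and on $\Lambda$. Then
$$S_L=\int_0^\infty e^{-m^2L^2v}F_L(v)\,dv,\qquad F_L(v)=L^4\big[p^\Lambda_{L^2v}(0)-p_{L^2v}(0)\big]-1 .$$
Put $\Theta(v)=\sum_{l\in\mathbb Z}e^{-4\pi^2l^2v}$ and $F(v)=\Theta(v)^4-(4\pi v)^{-2}-1$.

Each kernel is the fourth power of a one-dimensional kernel. Expanding the cosine in the Fourier formulas shows that these one-dimensional kernels, multiplied by $L$, equal $\Theta(v)$ and $(4\pi v)^{-1/2}$ up to $O(L^{-2}v^{-3/2})$. So the integral of $|F_L-F|$ over $v\ge L^{-1/4}$ is $O(1/L)$.

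For $v<L^{-1/4}$, both $F_L+1$ and $F+1$ come only from paths that wind around the torus, and both are $O(L^4e^{-cL^{1/4}})$. Since $|F(v)|\lesssim(1+v)^{-2}$ and $m^2L^2=\lambda^{-1/2+o(1)}$, we conclude that
$$S_L=\int_0^\infty F(v)\,dv+O(\lambda^{-1/2+o(1)}).$$

For $\operatorname{Re}z>2$, Jacobi's four-square theorem gives, with $\mathbf\Gamma$ the gamma function,
$$\int_0^\infty v^{z-1}(\Theta^4-1)\,dv=\frac{\mathbf\Gamma(z)}{(4\pi^2)^z}\,8\,(1-4^{1-z})\,\zeta(z)\,\zeta(z-1).$$
Splitting the integral at $v=1$ shows that its continuation to $0<\operatorname{Re}z<2$ is $\int_0^\infty v^{z-1}F\,dv$. As $z\to1$, we have $(1-4^{1-z})\zeta(z)\to\ln4$ and $\zeta(z-1)\to-1/2$. Therefore
$$\int_0^\infty F(v)\,dv=-\frac{\ln4}{\pi^2}.$$
Up to sign, this is the known shape coefficient of the four-dimensional cubic torus [13].
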